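# L-embedded Banach spaces are 1-Plichko

Claude

*Autonomous unpublished manuscript*

**Abstract.** Preduals of von Neumann algebras and of JBW\*-triples are known to be 1-Plichko. We prove this for every Banach space that is an L-summand in its bidual. In density at most $\aleph_1$ we obtain a 1-norming Markushevich basis, and not merely a countably 1-norming one. For large densities this strengthening fails even for finite von Neumann algebras. We also show that every L-embedded space is the unique predual of its dual, and we prove a conjecture of Pfitzner on property (X).

## 1. Introduction

A Banach space $X$ is *1-Plichko* if it has a linearly dense subset $G$ for which
$$\Sigma(G)=\{f\in X^*:\ \{x\in G: f(x)\neq0\}\text{ is countable}\}$$
is 1-norming. Equivalently, $X$ has a countably 1-norming Markushevich basis (M-basis), or a commutative 1-projectional skeleton; see [2, Theorem A] and [13]. If one can have $\Sigma(G)=X^*$, then $X$ is *weakly Lindelöf determined* (WLD). An M-basis $(x_i,f_i)$ is *(1-)norming* if the linear span of the $f_i$ is already (1-)norming.

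The space $X$ is *L-embedded* if $X^{**}=X\oplus_1X_s$ for some subspace $X_s$. Examples include the following [1, 10]:

- preduals of von Neumann algebras and of JBW\*-triples;
- duals of M-embedded spaces;
- subspaces of $L_1$ whose unit ball is closed in measure;
- quotients of L-embedded spaces by L-embedded subspaces.

**Previous results.** Kalenda [11] proved that preduals of semifinite von Neumann algebras are 1-Plichko. Bohata, Hamhalter and Kalenda proved it for all von Neumann algebras [2], and then for JBW\*-algebras [3]. The most general result I know is due to these authors with Peralta and Pfitzner [4]: the predual of a JBW\*-triple is 1-Plichko, and it is WLD exactly when the triple is $\sigma$-finite, in which case it is weakly compactly generated (WCG). All these proofs use the algebraic structure.

Pfitzner [14] proved that *separable* L-embedded spaces have property (X), recalled in Section 7, and hence are unique preduals. Hájek [8] constructed a Hilbert generated space with no norming M-basis.

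**New results.** Scalars may be real or complex.

**Theorem A.** *Every L-embedded Banach space is 1-Plichko.*

**Theorem B.** *For an L-embedded space $X$ the following are equivalent:*

1. *$X$ contains no isomorphic copy of $\ell_1(\omega_1)$;*
2. *$X$ is WLD;*
3. *$X$ is a subspace of a WCG space.*

**Theorem C.** *(a) Every L-embedded space of density at most $\aleph_1$ has a 1-norming M-basis.*

*(b) There is a von Neumann algebra with a faithful normal tracial state whose predual has no norming M-basis.*

Part (a) strengthens the conclusion of [2] already for von Neumann algebras. Part (b) shows that the word "countably" cannot be removed from the main theorem of [2] in general. We do not determine the least density of such an example.

Call a set $\Gamma$ *measurable* if some nonzero finite countably additive measure, defined on all subsets of $\Gamma$, vanishes on singletons.

**Theorem D.** *Let $X$ be L-embedded.*

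*(a) If $E\subset X^{**}$ is a closed subspace and the natural map $X^*\to E^*$ is a surjective isometry, then $E=X$. Thus $X$ is the strongly unique predual of $X^*$.*

*(b) $X$ has property (X) if and only if it contains no isomorphic copy of $\ell_1(\Gamma)$ with $\Gamma$ measurable.*

Part (a) answers the uniqueness problem of [10, p. 123] without the separability assumed in [14]. Part (b) proves the conjecture in [14, Remark 3].

**Conventions.** Throughout, $X$ is L-embedded. Except in Section 6 we regard it as a real space; taking real parts identifies the complex and real duals and biduals. For $z\in X^{**}$ write $z=z_a+z_s$ with $z_a\in X$ and $z_s\in X_s$. Thus
$$\|z-x\|=\|z_a-x\|+\|z_s\|\qquad(x\in X).$$

We often use the following standard fact.

**(F)** *Let $C\subset X$ be convex and $z\in\overline C^{w^*}\subset X^{**}$. If $y_1,\dots,y_n\in X$ and $\|z-y_i\|<t_i$, then $z$ lies in the weak\* closure of $\{x\in C:\|x-y_i\|<t_i\text{ for all }i\}$.*

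Indeed, after intersecting $C$ with a convex weak\* neighbourhood of $z$, it suffices to show that this set is nonempty. Otherwise we could separate $\{((x-y_i)/t_i)_i:x\in C\}$ from the open unit ball of $\ell_\infty^n(X)$. This is impossible, since its weak\* closure contains a point of norm less than one.

## 2. A canonical subspace of the dual

For a subspace $Y\subset X$ and $x\in X$ put
$$r_Y(x)=\inf_{y\in Y}\big(\|x+y\|-\|y\|\big),\qquad q_Y(x)=\|x\|-\max\{r_Y(x),0\}.$$
Both functions are absolutely homogeneous, $0\le q_Y\le\|\cdot\|$, and $q_Y$ increases with $Y$. Also
$$\|y+tx\|\ge\|y\|+|t|\,r_Y(x)\qquad(y\in Y,\ t\in\mathbb R).\tag{1}$$
Define
$$D=D(X)=\{f\in X^*: f\le c\,q_Y\text{ for some }c>0\text{ and some separable }Y\}.$$
Informally, $f\in D$ if $f$ is small on the vectors that are almost L-orthogonal to some separable subspace. Clearly $D$ is a linear subspace, invariant under the adjoints of surjective isometries of $X$.

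For $r>0$, call $(x_i)$ an *$r$-family* if $\|\sum a_ix_i\|\ge r\sum|a_i|$ for all finitely supported $(a_i)$ with $\sum a_i=0$. Translates of $r$-families are $r$-families. By (1), a well-ordered family is an $r$-family whenever $r_{Y_i}(x_i)\ge r$ for subspaces $Y_i\supset\{x_j:j<i\}$.

**Lemma 2.1.** *If $z\in X^{**}$ lies in the weak\* closed convex hull of every cofinite part of an $r$-family, then $\|z_s\|\ge r$.*

*Proof.* Let $t>\|z_s\|$. By (F), two disjointly supported convex combinations of the family lie within $t$ of $z_a$. Their distance is at least $2r$, so $r\le t$. ∎

The next lemma uses convex blocks in the spirit of James's distortion theorem.

**Lemma 2.2.** *For $f\in B_{X^*}$ the following are equivalent.*

*(a) $f\in D$.*

*(b) For every $r>0$ and every $r$-family $(x_\alpha)_{\alpha<\omega_1}$ there is $\alpha$ with $f(x_\alpha)+r\le\|x_\alpha\|$.*

*(c) For every $v\in X$ there is a separable $Y$ such that $f(x+v)+r_Y(x)\le\|x+v\|$ for all $x\in X$.*

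*(d) $f\le q_Y$ for some separable $Y$.*

*Proof.* (a)⇒(b). Let $f\le cq_Y$ with $Y$ separable, and suppose that $(x_\alpha)$ violates (b). Passing to an uncountable subfamily, we may assume that it is bounded and that, for some $\delta>0$,
$$\|x\|-f(x)\le r-\delta\tag{2}$$
for every $x=x_\alpha$. Then (2) holds on each set $C_\alpha=\operatorname{conv}\{x_\beta:\beta\ge\alpha\}$. Put
$$K=\bigcap_\alpha\overline{C_\alpha}^{w^*}\neq\emptyset,\qquad \rho=\inf_{z\in K}\|z_s\|.$$
By Lemma 2.1, $\rho\ge r$.

Let $\varepsilon>0$. Some $u\in X$ has distance less than $\rho+\varepsilon$ from $K$. By (F), choose $b_\alpha\in C_\alpha$ such that $w_\alpha=b_\alpha-u$ has norm less than $\rho+\varepsilon$.

Every weak\* cluster point $z$ of the net $(b_\alpha)$ belongs to $K$ and satisfies $\|z_a-u\|+\|z_s\|\le\rho+\varepsilon$. Hence $\|z_a-u\|\le\varepsilon$, and $\|z-u+y\|\ge\|y\|+\rho-\varepsilon$ for all $y\in X$. By weak\* compactness and lower semicontinuity of the norm,
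$$\liminf_\alpha\|w_\alpha+y\|\ge\|y\|+\rho-\varepsilon\qquad(y\in X).$$

Apply this to a countable dense subset of $Y'=Y+\mathbb Ru$. Since countable subsets of $\omega_1$ are bounded, some $\alpha$ satisfies $r_{Y'}(w_\alpha)\ge\rho-\varepsilon$. Then $q_Y(w_\alpha)\le2\varepsilon$, and
$$\|b_\alpha\|-f(b_\alpha)\ge\|u\|+\rho-\varepsilon-f(u)-2c\varepsilon\ge r-(2c+1)\varepsilon .$$
For small $\varepsilon$ this contradicts (2).

(b)⇒(c). Suppose that (c) fails for $v$. Recursively choose $x_\alpha\in X$ and rationals $t_\alpha$, for $\alpha<\omega_1$, with
$$r_{Y_\alpha}(x_\alpha)>t_\alpha>\|x_\alpha+v\|-f(x_\alpha+v)\ge0,\qquad Y_\alpha=\operatorname{span}\{x_\beta:\beta<\alpha\}.$$
Uncountably many $t_\alpha$ have the same value $r$. The corresponding vectors $x_\alpha+v$ form an $r$-family violating (b).

For (c)⇒(d), take $v=0$ and use $\|f\|\le1$. The implication (d)⇒(a) is trivial. ∎

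We record two consequences, of (d) and (b) respectively.

**(D1)** The weak\* closure of a countable subset of $B_D$ is contained in $B_D$. In particular, $D$ is norm closed.

**(D2)** If $V\subset X$ is an L-embedded subspace and $f\in D(X)$, then $f|_V\in D(V)$.

**Lemma 2.3.** *$D^\perp\subset X_s$.*

*Proof.* Let $z\in D^\perp$ and $\varepsilon>0$. Choose $h\in B_{X^*}$ with $z(h)>\|z\|-\varepsilon$. By Goldstine's theorem, $z$ lies in the weak\* closure of the convex set
$$A=\{x\in X:\|x-z_a\|\le\|z_s\|,\ h(x)\ge\|z\|-\varepsilon\}.$$
For separable $Y$ consider the continuous seminorm
$$p_Y(x)=\inf\Big\{\sum_{i=1}^nq_Y(w_i): n\in\mathbb N,\ x=\sum_{i=1}^nw_i\Big\}.$$
We have $\inf_Ap_Y=0$. Otherwise separation gives a linear $f\le p_Y\le q_Y$ with $\inf_Af>0$, and then $f\in D$ and $z(f)>0$.

We can therefore choose recursively, for $\alpha<\omega_1$, vectors $w_{\alpha,1},\dots,w_{\alpha,n_\alpha}$ such that
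$$\sum_iw_{\alpha,i}\in A,\qquad\sum_iq_{Y_\alpha}(w_{\alpha,i})<\varepsilon,$$
where $Y_\alpha$ is the span of all vectors chosen at earlier stages. Uncountably many stages have the same $n_\alpha=n$ and a common bound for the norms. Among these choose $\alpha_1<\alpha_2<\cdots$ so that the limits
$$t_i=\lim_k\|w_{\alpha_k,i}\|,\qquad\rho_i=\lim_k\max\{r_{Y_{\alpha_k}}(w_{\alpha_k,i}),0\}$$
exist for $i\le n$. Then $\sum_i(t_i-\rho_i)\le\varepsilon$.

Let $z^i$ be the weak\* limit of $(w_{\alpha_k,i})_k$ along a fixed free ultrafilter. If $0<r<\rho_i$, a tail of this sequence is an $r$-family. Lemma 2.1 gives $\|z^i_s\|\ge\rho_i$, and so $\|z^i_a\|\le t_i-\rho_i$.

Thus $z'=\sum_iz^i\in\overline A^{w^*}$ satisfies $\|z'_a\|\le\varepsilon$ and $\|z'_s\|\le\|z'-z_a\|\le\|z_s\|$. Therefore
$$\|z_a\|+\|z_s\|-\varepsilon\le z'(h)\le\|z'\|\le\varepsilon+\|z_s\|.$$
As $\varepsilon$ was arbitrary, $z_a=0$. ∎

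**Corollary 2.4.** *Every $\zeta\in D^*$ has an extension $z\in X^{**}$ with $\|z-y\|=\|\zeta-y|_D\|$ for all $y\in X$. In particular (take $\zeta=0$), $D$ is 1-norming.*

*Proof.* Let $z$ be a norm-preserving extension, and let $\xi\in D^\perp\subset X_s$. From $\|z\|\le\|z+\xi\|$ we get $\|z_s\|\le\|z_s+\xi\|$, and hence $\|z-y\|\le\|z-y+\xi\|$. So $\|z-y\|=\operatorname{dist}(z-y,D^\perp)=\|\zeta-y|_D\|$. ∎

## 3. The projections

Following Kubiś [13], we use elementary submodels. Fix a sufficiently large regular cardinal $\theta$. A *model* is an elementary submodel $N\prec H(\theta)$ with $|N|<\theta$ that has $X$, its norm and its operations as elements. In the complex case this includes multiplication by $i$.

We use the following standard facts. Objects definable from elements of $N$, such as $D$, belong to $N$. A true existential statement with parameters in $N$ has a witness in $N$. A countable element of $N$ is a subset of $N$.

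Put
$$X_N=\overline{X\cap N},\qquad\|x\|_N=\sup\{f(x):f\in B_D\cap N\}.$$
Then $X_N$ is a closed subspace containing every separable subspace $Y\in N$. Since $D$ is 1-norming, the seminorm $\|\cdot\|_N$ agrees with the norm on $X_N$.

The next lemma is close to Rao's work on locally 1-complemented subspaces [15]. The one after it adapts the familiar compactness construction of Hahn–Banach extension operators.

**Lemma 3.1.** *If $z\in X_N^{\perp\perp}$, then $z_a\in X_N$. In particular, $X_N$ is L-embedded.*

*Proof.* Let $t>\|z_s\|$ be rational, and put $C=\{y\in X_N:\|y-z_a\|<t\}$. By (F), $z\in\overline C^{w^*}$.

Every finite subset of $C\cap N$ lies in a ball of radius $t$, and by elementarity the centre can be taken in $X\cap N$. By weak\* compactness there is $v\in X_N^{\perp\perp}$ with $\|v-y\|\le t$ for all $y\in C\cap N$, and hence for all $y\in C$.

Thus $\|v_a-y\|\le t-\|v_s\|$ on $C$, which gives $\|v_a-z\|\le t-\|v_s\|$. This says that $\|v-z_a\|\le t-\|z_s\|$. By (F), $\operatorname{dist}(z_a,X_N)\le t-\|z_s\|$. Now let $t\downarrow\|z_s\|$. ∎

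**Lemma 3.2.** *For every $x\in X$ there is $z\in X_N^{\perp\perp}$ with $\|z-y\|=\|x-y\|_N$ for all $y\in X_N$.*

*Proof.* Take $y_1,\dots,y_n\in X\cap N$ with $n\geq1$, and $f_1,\dots,f_m\in D\cap N$. Take rationals $t_i>\|x-y_i\|_N$ and $s_j>f_j(x)$. We claim that some $x'\in X\cap N$ satisfies
$$\|x'-y_i\|<t_i,\qquad f_j(x')<s_j\qquad\text{for all }i,j.\tag{3}$$
Choose rationals $t_i'\in(\|x-y_i\|_N,t_i)$ and $s_j'\in(f_j(x),s_j)$. For $g\in D$ let $p(g)$ be the infimum of
$$\sum_i\big(g_i(y_i)+t_i'\|g_i\|\big)+\sum_j\lambda_js_j'\tag{4}$$
over all representations $g=\sum_ig_i+\sum_j\lambda_jf_j$ with $g_i\in D$ and $\lambda_j\ge0$.

If $p(0)<0$, then some representation of $0$ belonging to $N$ makes (4) negative. But for $g_i\in D\cap N$ we have $g_i(x)\le g_i(y_i)+t_i'\|g_i\|$. So (4) is then at least $(\sum g_i+\sum\lambda_jf_j)(x)=0$, a contradiction.

Hence $p(0)=0$, and $p$ is a finite sublinear functional. Any linear $\zeta\le p$ satisfies $\|\zeta-y_i|_D\|\le t_i'$ and $\zeta(f_j)\le s'_j$. Corollary 2.4 and (F) now give a solution of (3) in $X$, and elementarity gives one in $N$. This proves the claim.

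By weak\* compactness there is $z\in X_N^{\perp\perp}$ with $\|z-y\|\le\|x-y\|_N$ for $y\in X\cap N$, and $z(f)\le f(x)$ for $f\in D\cap N$. By symmetry $z$ agrees with $x$ on $D\cap N$, which gives the reverse norm inequality. Equality extends to $y\in X_N$ by continuity. ∎

**Proposition 3.3.** *For every model $N$ we have $X=X_N\oplus(D\cap N)_\perp$. The associated projection $P_N$ onto $X_N$ satisfies $\|P_Nx\|=\|x\|_N\le\|x\|$.*

*Proof.* Given $x$, take $z$ from Lemma 3.2 and put $w=x-z_a$. Since $z_a\in X_N$ by Lemma 3.1,
$$\|w+y\|_N=\|y\|+\|z_s\|\qquad(y\in X_N).\tag{5}$$
Let $f\in B_D\cap N$ and $y\in X\cap N$. The separable subspace in Lemma 2.2(c), for $v=y$, can be chosen in $N$. It is then contained in $X_N$, so
$$f(w+y)+r_{X_N}(w)\le\|w+y\|.$$
Taking the supremum over $f$ and using (5), we get
$$\|z_s\|+r_{X_N}(w)\le\|w+y\|-\|y\|.$$
The infimum of the right side over $y\in X\cap N$ is $r_{X_N}(w)$. Hence $z_s=0$.

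By (5), $\|w\|_N=0$, that is, $w\in(D\cap N)_\perp$. The remaining assertions follow because $\|\cdot\|_N$ is the norm on $X_N$ and vanishes on $(D\cap N)_\perp$. ∎

A *chain* is an increasing family $(N_\alpha)_{\alpha\le\kappa}$ of models, with unions at limit ordinals. For a chain we write $P_\alpha=P_{N_\alpha}$ and $\Delta_\alpha=P_{\alpha+1}-P_\alpha$.

**Lemma 3.4.** *Let $M$ and $N$ be models.*

*(a) If $M\subset N$, then $P_MP_N=P_NP_M=P_M$. Along a chain, $\alpha\mapsto P_\alpha x$ is norm continuous for every $x$.*

*(b) A bounded operator $T\in N$ with $T^*D\subset D$ commutes with $P_N$. In particular, $P_N$ is complex linear if $X$ is complex.*

*(c) $P_N^*f=f$ for $f\in D\cap N$. If $M$ is countable, then $P_M^*X^*\subset D$.*

*(d) $P_N^*D\subset D$.*

*(e) For every chain and every $f\in D$, the set $\{\alpha:\Delta_\alpha^*f\ne0\}$ is countable.*

*Proof.* (a) The ranges increase and the kernels decrease. At a limit ordinal $\beta$ we have $P_\alpha x=P_\alpha P_\beta x\to P_\beta x$, since $\bigcup_{\alpha<\beta}X_{N_\alpha}$ is dense in $X_{N_\beta}$.

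(b) The operator $T$ preserves both the range and the kernel of $P_N$.

(c) The first assertion is clear. The weak\* compact convex sets $P_M^*B_{X^*}$ and $\overline{B_D\cap M}^{w^*}$ have the same support function $\|P_Mx\|=\|x\|_M$, so they coincide. Now apply (D1).

(d) Let $f\in D$, and choose a countable model $M$ with $f,N\in M$. Then $M'=M\cap N$ is a countable model, by the Tarski–Vaught test.

The space $V=X_N$ belongs to $M$ and is L-embedded. Each point of $V\cap M$ is the limit of a sequence from $X\cap N$, and this sequence can be chosen in $M$. Hence $\overline{V\cap M}=X_{M'}$. Proposition 3.3, applied to $V$ and $M$, gives
$$V=X_{M'}\oplus W,\qquad W=(D(V)\cap M)_\perp\subset V.$$
By (D2), every element of $D\cap M$ vanishes on $W$. So both $f$ and $P_{M'}$ vanish on $W$, and $f=f\circ P_{M'}$ on $V$. Consequently $P_N^*f=f\circ P_{M'}P_N=P_{M'}^*f$, which lies in $D$ by (c).

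(e) Put $f_\xi=P_\xi^*f$; by (d), $f_\xi\in D$. Take a countable model $M$ having $f$ and $(P_\xi)_{\xi\le\kappa}$ as elements. We show that $\Delta_\alpha^*f=0$ whenever $\alpha<\kappa$ and $\alpha\notin M$.

Let $\beta\le\kappa$ be the least ordinal of $M$ above $\alpha$, and let $\gamma=\sup(M\cap\beta)\le\alpha$. Both are limit ordinals. For $x\in X\cap M$ and $n\in\mathbb N$, part (a) and elementarity give $\xi\in M\cap\beta$ such that $\|P_\eta x-P_\beta x\|<1/n$ for all $\eta\in[\xi,\beta]$. Thus $P_\gamma x=P_\beta x$, and $f_\gamma=f_\beta$ on $X_M$.

Both functionals also vanish on $\ker P_M$. Indeed, $f_\beta\in D\cap M$, and $f_\gamma$ is the weak\* limit of the functionals $f_\xi\in D\cap M$ for $\xi\in M\cap\beta$. So $f_\gamma=f_\beta$. Applying $P_\alpha^*$ and $P_{\alpha+1}^*$ gives $f_\alpha=f_\gamma=f_{\alpha+1}$. ∎

## 4. Proof of Theorem A

We now use the usual induction on density; compare [12, 13].

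*Claim. If $Q$ is a bounded projection on $X$ with $Q^*D\subset D$, then $QX$ has a linearly dense subset on which every $f\in D$ has countable support.*

This is trivial if $\kappa=\operatorname{dens}QX$ is countable. Otherwise take a chain $(N_\alpha)_{\alpha\le\kappa}$ with $Q\in N_0$, $|N_\alpha|\le|\alpha|+\aleph_0$ and $QX\subset X_{N_\kappa}$.

By Lemma 3.4, the operators $P_0Q$ and $\Delta_\alpha Q$ are projections whose adjoints preserve $D$. Their ranges have density less than $\kappa$ and together span a dense subspace of $QX$. Take the union of the sets that the induction hypothesis gives for these ranges. By Lemma 3.4(e), each $f\in D$ has countable support on this union. The claim follows.

For $Q=I$ we get a linearly dense set $G\subset X$ with $D\subset\Sigma(G)$. Since $D$ is 1-norming, $X$ is 1-Plichko as a real space. If $X$ is complex and $\operatorname{Re}f\in D$, then $\operatorname{Im}f\in D$ by invariance under isometries. So the same set $G$ works over $\mathbb C$. ∎

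**Remark.** In fact $D=\Sigma(G)$. Given $f\in\Sigma(G)$, take a countable model $M$ with $f,G\in M$. Then $P_Mx=x$ for $x\in G\cap M$, while $P_Mx=0$ and $f(x)=0$ for $x\in G\setminus M$. Hence $f=P_M^*f\in D$.

For a von Neumann algebra, invariance under multiplication by unitaries makes $D$ a two-sided ideal. By the last proposition of [2], it is therefore the subspace found there.

## 5. Proof of Theorem B

The implications (3)⇒(2)⇒(1) hold in every Banach space [9]. Assume (1).

First we show that $D=X^*$. Otherwise, for each separable $Y$ there is a unit vector $x$ with $r_Y(x)>0$. Choose such vectors $x_\alpha$, $\alpha<\omega_1$, where $Y_\alpha$ is the span of the predecessors over the original scalar field. For some $r>0$, uncountably many satisfy $r_{Y_\alpha}(x_\alpha)\ge r$. These span a copy of $\ell_1(\omega_1)$ by inequality (1), which also holds for complex $t$ when $Y$ is a complex subspace.

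Fix a countable model $M$, and let
$$\partial(y;x)=\inf_{t>0}\frac{\|y+tx\|-\|y\|}{t}.$$
This function is sublinear in $x$ and upper semicontinuous in $y$.

*Claim. If $w\in B_X\cap\ker P_M$ and $\delta>0$ is rational, then the closed set $\{y\in X_M:\partial(y;w)\ge\delta\}$ is nowhere dense in $X_M$.*

Suppose instead that it contains $U\cap X_M$, where $U$ is a closed ball with centre $y_0\in X\cap M$ and rational radius $\eta>0$. Consider the following assertion about countable sets $A\subset X$ and $F\subset X^*$:
$$\text{there is }v\in B_X\cap F_\perp\text{ with }\partial(y;v)\ge\delta\text{ for all }y\in U\cap\operatorname{span}A.$$
It holds for all $A,F\in M$, with $v=w$. By elementarity it holds for all $A$ and $F$.

Build a chain $(N_\alpha)_{\alpha\le\omega_1}$ with $N_0=M$ and $N_\alpha$ countable for $\alpha<\omega_1$, such that $N_{\alpha+1}$ contains a witness $v_\alpha$ for $A=X\cap N_\alpha$ and $F=X^*\cap N_\alpha$. Then $\Delta_\alpha v_\alpha=v_\alpha$. For a convex combination, adding the terms in increasing order of index gives
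$$\Big\|y_0+\eta\sum_i\lambda_iv_{\alpha_i}\Big\|\ge\|y_0\|+\eta\delta .$$
So all convex combinations of the $v_\alpha$ have norm at least $\delta$. Hence some $f\in X^*=D$ satisfies $f(v_\alpha)\ge\delta$ for all $\alpha$. This contradicts Lemma 3.4(e) and proves the claim.

Let $x=u+w$ with $u\in X_M$ and $w\in\ker P_M$. By the claim, Baire's theorem and Mazur's theorem on generic smoothness in the separable space $X_M$, there is $y\in X_M$ with
$$\partial(y;\pm w)\le0,\qquad\partial(y;u)+\partial(y;-u)=0.$$
By sublinearity, $\|ny+x\|+\|ny-x\|-2\|ny\|\to0$. Thus for every $\varepsilon>0$ the countably many sets
$$A_y=\{x\in B_X:\|y+x\|+\|y-x\|\le2\|y\|+2\varepsilon\},\qquad y\in X\cap M,$$
cover $B_X$. If $z\in\overline{A_y}^{w^*}$, then
$$2\|y\|+2\|z_s\|\le\|y+z\|+\|y-z\|\le2\|y\|+2\varepsilon.$$
So $\overline{A_y}^{w^*}\subset X+\varepsilon B_{X^{**}}$.

Fabian, Montesinos and Zizler [6] proved that $X$ is a subspace of a WCG space if and only if, for every $\varepsilon>0$, $B_X$ is a countable union of sets whose weak\* closures lie in $X+\varepsilon B_{X^{**}}$. This gives (3). The scalar field is immaterial, because (3) is equivalent to the dual ball being Eberlein compact. ∎

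## 6. Proof of Theorem C

In this section we use the original scalar field.

### Part (a)

Take a chain $(N_\alpha)_{\alpha\le\omega_1}$ with $N_\alpha$ countable for $\alpha<\omega_1$ and $P_{\omega_1}=I$. Write $X_\alpha=P_\alpha X$.

We choose M-bases of the separable spaces $X_0$ and $\Delta_\alpha X$, and extend their functionals to $X$ by composing with $P_0$ or $\Delta_\alpha$. The union is a biorthogonal system whose vectors are linearly dense.

Let $Z_\alpha\subset P_\alpha^*X^*$ be the span of the functionals chosen for $X_0$ and for $\Delta_\beta X$, $\beta<\alpha$. It suffices to arrange that each $Z_\alpha$ is 1-norming for $X_\alpha$. We use Markushevich's theorem [9, Chapter 1]: a separable space has an M-basis such that the span of its functionals contains a prescribed countable set. This handles $\alpha=0$, and limit steps are automatic.

Suppose that $Z_\alpha$ is 1-norming for $X_\alpha$, and let $z\in X^{**}$ annihilate $Z_\alpha+X_\alpha^\perp$. By Lemma 3.1, $z_a\in X_\alpha$. Since $z_a=-z_s$ on $Z_\alpha$, we get $\|z_a\|\le\|z_s\|$. Hence
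$$\|x-z\|=\|x-z_a\|+\|z_s\|\ge\|x\|\qquad(x\in X).$$
This means that $Z_\alpha+X_\alpha^\perp$ is 1-norming for $X$.

Applying the contraction $P_{\alpha+1}^*$, we see that $Z_\alpha+\Delta_\alpha^*X^*$ is 1-norming for $X_{\alpha+1}$. By separability, $Z_\alpha$ and countably many elements of $\Delta_\alpha^*X^*$ already span a subspace that is 1-norming for $X_{\alpha+1}$. Markushevich's theorem for $\Delta_\alpha X$ completes the step. ∎

### Part (b)

Let $B=L_\infty[0,1]$. Let $\mathcal Z$ be the set of linear subspaces of $B$ of at most countable algebraic dimension. Let $\mathcal S$ be the set of Borel subsets of $[0,1]$ of measure at most $1/2$.

For each $Z\in\mathcal Z$ fix $S(Z)\in\mathcal S$ such that
$$\|g1_{S(Z)}\|_\infty=\|g\|_\infty\qquad(g\in Z).\tag{6}$$
To obtain it, let $(g_k)_{k\ge1}$ list a countable dense subset of $Z$, each element infinitely often. For each $k$ take a set of measure in $(0,2^{-k-1}]$ on which $|g_k|>\|g_k\|_\infty-1/k$, and form the union.

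**A colouring.** We use a tree diagonalization of a kind familiar from infinite graph colouring. Define sets $\Gamma_d$, $d\ge1$, recursively. Let $\Lambda_d$ be the set of all maps $\Gamma_1\times\dots\times\Gamma_{d-1}\to\mathcal Z$, the empty product being a point. Let $\Gamma_d$ be the set of transfinite sequences in $\mathcal S$ of length less than $|\Lambda_d|^+$.

We regard the sets $\Gamma_d$ as disjoint. Write $s\sqsubset t$ if $s$ and $t$ lie in the same $\Gamma_d$ and $s$ is a proper initial segment of $t$. In that case put $c(s,t)=t(\operatorname{length}s)\in\mathcal S$.

*Claim. For every $F:\Gamma_1\times\dots\times\Gamma_d\to\mathcal Z$ there are $Z\in\mathcal Z$ and pairs $s_j\sqsubset t_j$ in $\Gamma_j$ such that $F$ has the constant value $Z$ on $\prod_{j\le d}\{s_j,t_j\}$, and $c(s_j,t_j)=S(Z)$ for all $j\le d$.*

The case $d=0$ is trivial. Assume the claim for $d-1$, and for each $H\in\Lambda_d$ fix a corresponding space $Z_H$ and pairs. For $s\in\Gamma_d$ put $H_s=F(\cdot,s)\in\Lambda_d$. Define a sequence $e$ of length $|\Lambda_d|^+$ recursively by
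$$e(\alpha)=S(Z_{H_{e|\alpha}}).$$
Two of its proper initial segments $s_d\sqsubset t_d$ satisfy $H_{s_d}=H_{t_d}=:H$. Then $c(s_d,t_d)=S(Z_H)$. Adding this pair to those fixed for $H$ proves the claim.

**The algebra.** Let $V$ be the vector space over $\mathbb Z/2$ with basis $\bigcup_d\Gamma_d$. Let $\sigma$ be the bicharacter on $V\times V$, with values in the group of $\pm1$-valued elements of $B$, given on basis vectors by
$$\sigma(s,t)=2\cdot1_{c(s,t)}-1\quad\text{if }s\sqsubset t,\qquad\sigma(s,t)=1\quad\text{otherwise}.$$
Let $B$ act by multiplication on $\ell_2(V;L_2[0,1])$, and define unitaries $u_v$ by $u_v(\xi\delta_w)=\sigma(v,w)\xi\delta_{v+w}$. They commute with $B$ and satisfy $u_vu_w=\sigma(v,w)u_{v+w}$.

Let $\mathcal A$ be the von Neumann algebra generated by $B$ and the $u_v$. The state $\tau$ given by the cyclic vector $1\delta_0$ satisfies $\tau(b)=\int b$ and $\tau(bu_v)=0$ for $b\in B$ and $v\ne0$. So $\tau$ is a normal trace. It is faithful, because a cyclic trace vector is separating. We view $x\in\mathcal A$ as the functional $f\mapsto\tau(fx)$ in $\mathcal A_*$, whose norm is $\|x\|_1=\tau(|x|)$.

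**No M-basis is norming.** Let $(x_i,f_i)$ be an M-basis of $\mathcal A_*$, and put $\mathcal F=\operatorname{span}\{f_i\}\subset\mathcal A$. For $f,x\in\mathcal A$ define $g_{f,x}\in B$ by
$$\int b\,g_{f,x}=\tau(fbx)\qquad(b\in B).$$
This is possible because $\|bx\|_1\le\|x\|\int|b|$. The same estimate shows that $Bx$ is separable in $\mathcal A_*$. So $Bx$ lies in the closed span of countably many $x_i$, and all but countably many $f_i$ vanish on it. Therefore
$$F(\gamma_1,\dots,\gamma_d)=\{g_{f,\,u_{\gamma_1}\cdots u_{\gamma_d}}:f\in\mathcal F\}$$
defines a map $\Gamma_1\times\dots\times\Gamma_d\to\mathcal Z$.

Take $Z$, $s_j$ and $t_j$ from the claim, and put
$$S=S(Z),\qquad x=\prod_{j=1}^d(u_{s_j}+u_{t_j}).$$
Expanding the product shows that $g_{f,x}\in Z$ for all $f\in\mathcal F$.

The $d$ factors are self-adjoint and commute with each other. The self-adjoint unitaries $u_{s_j}$ and $u_{t_j}$ commute under the central projection $1_S$ and anticommute under $1_{S^c}$. Hence
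$$|x|=1_S\prod_j(1+u_{s_j}u_{t_j})+2^{d/2}1_{S^c},\qquad\|bx\|_1=\int_S|b|+2^{d/2}\int_{S^c}|b| .$$
Let $f\in\mathcal F$ with $\|f\|\le1$. Testing against functions $b$ supported in $S$ gives $|g_{f,x}|\le1$ almost everywhere on $S$. By (6), $\|g_{f,x}\|_\infty\le1$, so $|\tau(fx)|\le1$.

On the other hand, $\|x\|_1\ge2^{d/2-1}$. As $d$ is arbitrary, $\mathcal F$ is not norming. ∎

## 7. Proof of Theorem D

Call $z\in X^{**}$ *normal* if $z(w^*\text{-}\sum f_n)=\sum z(f_n)$ for every weakly unconditionally Cauchy (wuC) series $\sum f_n$ in $X^*$. *Property (X)* of Godefroy and Talagrand [7] says that every normal element lies in $X$. We use Pfitzner's theorem [14] that separable L-embedded spaces have property (X).

If $z$ is normal, then $P_N^{**}z$ is normal as an element of $X_N^{**}$. Hence
$$P_N^{**}z\in X_N\quad\text{whenever }X_N\text{ has property (X)}.\tag{7}$$

**Lemma 7.1.** *Every normal $z$ belongs to $X+D^\perp$.*

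*Proof.* For a countable model $M$, the element $y_M=P_M^{**}z$ lies in $X_M$, by Lemma 3.1, Pfitzner's theorem and (7). If countable models $M_1\subset M_2\subset\cdots$ have union $M$, then $y_{M_n}=P_{M_n}y_M\to y_M$. Hence the net $(y_M)$, directed by inclusion, is Cauchy. Let $y$ be its limit. For $f\in D$ we have $z(f)=f(y_M)$ whenever $f\in M$. So $z-y\in D^\perp$. ∎

**Lemma 7.2.** *If $h\in B_{X^*}\cap N$, $y\in X_N$ and $w\in\ker P_N$, then $\|y+w\|\ge\|y\|+|h(w)|$.*

*Proof.* We may assume that $0\neq y\in X\cap N$. Choose $g_0\in h+D$ with $g_0(y)=\|y\|$, and let $D_0=\{f\in D:f(y)=0\}$. By Lemma 2.3, $D_0^\perp=D^\perp\oplus_1\mathbb Ry$. For $\xi\in D^\perp$ and $t\in\mathbb R$,
$$(\xi+ty)(g_0)=\xi(h)+t\|y\|\le\|\xi+ty\|.$$
Thus $\operatorname{dist}(g_0,D_0)\le1$.

So for each rational $\varepsilon>0$ there is $g\in h+D$ with $g(y)=\|y\|$ and $\|g\|<1+\varepsilon$. By elementarity we may take $g\in N$. Then $g(w)=h(w)$, and $(1+\varepsilon)\|y+w\|\ge\|y\|+h(w)$. Let $\varepsilon\to0$, and apply the same argument to $-h$. ∎

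**Proof of (a).** We first recall why every $z\in E$ is normal; this goes back to [7].

Let $g_n$ be the partial sums of a wuC series in $X^*$. Let $g$ and $g'$ be their limits for $\sigma(X^*,X)$ and $\sigma(X^*,E)$. Since $\lim\xi(g_n)$ exists for every $\xi\in X^{**}$, the set
$$\{\xi\in B_{X^{**}}:\lim_n\xi(g_n)=\xi(g)\}=\bigcap_k\bigcup_{n\ge k}\{\xi\in B_{X^{**}}:|\xi(g_n-g)|<1/k\}$$
is a weak\* $G_\delta$ set. It is dense, since it contains $B_X$. The corresponding set for $g'$ is a dense $G_\delta$ set too, since it contains $B_E$. By Baire's theorem, $g-g'$ vanishes on a dense subset of $B_{X^{**}}$. So $g=g'$, and the elements of $E$ are normal.

Now fix $h\in B_{X^*}$. Let $\tilde h$ be a $\sigma(X^*,E)$-cluster point of the net $(P_M^*h)$, indexed by the countable models. If $f\in B_D$ and $f,h\in M$, then Lemma 7.2 gives
$$(f+h-P_M^*h)(y+w)=f(y)+h(w)\le\|y+w\|\qquad(y\in X_M,\ w\in\ker P_M).$$
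Hence $\|f+h-\tilde h\|\le1$ for all $f\in B_D$. As $D$ is 1-norming, $\|x\|+(h-\tilde h)(x)\le\|x\|$ for all $x\in X$. So $\tilde h=h$.

Let $z\in E$. By Lemma 7.1 there is $y\in X$ with $z-y\in D^\perp$. If $y\in M$, then $z(P_M^*h)=h(P_My)=h(y)$ by Lemma 3.4(c). Passing to the cluster point gives $z(h)=h(y)$. Since $h$ was arbitrary, $z=y$.

Thus $E\subset X$. Since $E$ is closed and separates the points of $X^*$, we conclude that $E=X$. ∎

**Proof of (b).** Property (X) passes to subspaces and is invariant under isomorphisms, and $\ell_1(\Gamma)$ fails it when $\Gamma$ is measurable ([5, Proposition 12]; see [14]). This gives one implication.

Conversely, suppose that $X$ fails (X). Replace $X$ by an L-embedded subspace that fails (X) and has the least possible density $\kappa$. By Pfitzner's theorem, $\kappa$ is uncountable. By Lemma 7.1 there are a normal $z\in D^\perp$ and $h\in B_{X^*}$ with $z(h)\ne0$.

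Take a chain with $h\in N_0$, $|N_\alpha|<\kappa$ for $\alpha<\kappa$, and $P_\kappa=I$. For $\alpha<\kappa$, minimality, (7) and Lemma 3.4(d) give
$$P_\alpha^{**}z\in X\cap D^\perp=\{0\}.$$

Put $k_\alpha=\Delta_\alpha^*h$. By Lemma 7.2, $\|P_{\alpha+1}x\|\ge\|P_\alpha x\|+|k_\alpha(x)|$. Since $\|P_\alpha x\|$ is nondecreasing in $\alpha$,
$$\sum_{\alpha<\kappa}|k_\alpha(x)|\le\|x\|\qquad(x\in X).\tag{8}$$
So $k_A=w^*\text{-}\sum_{\alpha\in A}k_\alpha$ exists for every $A\subset\kappa$, and $\sum_nk_{A_n}$ is wuC whenever the $A_n$ are disjoint.

By normality, $\mu(A)=z(k_A)$ is a finite countably additive signed measure. It vanishes on singletons. The sum of all the $k_\alpha$ is $h-P_0^*h$, so the total mass of $\mu$ is $z(h)\ne0$.

Hence, for some $\delta>0$, the set $\Gamma=\{\alpha:\|k_\alpha\|>\delta\}$ has $|\mu|(\Gamma)>0$ and is therefore measurable. For $\alpha\in\Gamma$ choose $x_\alpha\in\Delta_\alpha B_X$ with $k_\alpha(x_\alpha)>\delta$. By (8), the bounded family $(x_\alpha)_{\alpha\in\Gamma}$ is equivalent to the unit vector basis of $\ell_1(\Gamma)$. In the complex case use the functionals $x\mapsto k_\alpha(x)-ik_\alpha(ix)$, which satisfy (8) with constant $2$. ∎
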